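# Stewart's recurrence is exact for large Towers of Hanoi, and the growth of Hanoi Schreier graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H_k(n)$ be the least number of moves that transfer a tower of $n$ disks using $k$ pegs. We prove that, for every $k\ge4$ and all sufficiently large $n$,
$$H_k(n)=\min_{1\le s<n}\bigl(2H_k(s)+H_{k-1}(n-s)\bigr).$$
It follows that the Frame–Stewart algorithm is optimal up to a factor $1+O(n^{-2/(k-2)})$, and that for each $k$ the Frame–Stewart conjecture reduces to a finite computation. For the Hanoi Towers groups, we determine the diameters of the finite Schreier graphs up to a constant factor, and the exact growth type of every orbital Schreier graph. This sharpens the diameter and growth theorems of Grigorchuk and Šunić.

## 1. Introduction

Logarithms are to base 2 unless indicated. Implied constants depend only on the number of pegs.

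The level-$n$ Schreier graph $\Gamma_n$ of the Hanoi Towers group $H^{(k)}$ is, apart from loops, the graph of legal moves of $n$ disks on $k$ pegs [GŠ]. Let $D_k(n)$ be its diameter, and let $H_k(n)$ be the distance from $0^n$ to $1^n$. For an infinite word $\xi$, let $\gamma_\xi(\rho)$ be the size of the ball of radius $\rho$ about $\xi$ in the orbital Schreier graph $\Gamma_\xi$.

The algorithms of Frame and Stewart [F, St] give $H_k(n)\le\Phi_k(n)$, where $\Phi_3(n)=2^n-1$, $\Phi_k(0)=0$, $\Phi_k(1)=1$, and
$$\Phi_k(n)=\min_{1\le s<n}\bigl(2\Phi_k(s)+\Phi_{k-1}(n-s)\bigr).$$
The Frame–Stewart conjecture asserts that $H_k=\Phi_k$. It is known [KMP] that for $n\ge1$,
$$\Phi_k(n)-\Phi_k(n-1)=2^j,\quad\text{where $j\ge0$ is least with } n\le\binom{j+k-2}{k-2}.\tag{1}$$
Consequently
$$\Phi_k(n)\asymp \nu^{k-3}2^{\nu},\qquad\text{where }\ \nu=\bigl((k-2)!\,n\bigr)^{1/(k-2)}.\tag{2}$$

### Previous results

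- Grigorchuk and Šunić [GŠ], building on Szegedy [Sz], obtained $\log D_k(n)\asymp n^{1/(k-2)}$ and $\log\gamma_{000\dots}(\rho)\asymp(\log\rho)^{k-2}$.
- Bondarenko [Bon] proved intermediate growth of every $\Gamma_\xi$ for $k\ge4$, with upper bound $k^{C(\log\rho)^{k-2}}$.
- Chen and Shen [CS] proved $H_k(n)=\Omega(2^\nu)$.
- Bousch [Bou] proved that $H_4(n)=\Phi_4(n)$ for all $n$.
- Grosu [Gr] proved $H_k(n)=\Omega(\nu2^\nu)$ for $k\ge5$.

To my knowledge, Grosu's is the best established lower bound for $k\ge5$. It falls short of $\Phi_k(n)$ by the unbounded factor $\nu^{k-4}$. Proofs of the full conjecture have been announced but not accepted; see [BH+].

### New results

**Theorem A.** For every $k\ge4$ there is an effectively computable $n_0(k)$ such that, for all $n\ge n_0(k)$,
$$H_k(n)=\min_{1\le s<n}\bigl(2H_k(s)+H_{k-1}(n-s)\bigr).$$

Hence, if $H_j(n)=\Phi_j(n)$ for the finitely many pairs with $5\le j\le k$ and $n<n_0(j)$, then the Frame–Stewart conjecture holds for $k$ pegs. Unconditionally, for fixed $k$, the number $H_k(n)$ can be computed in time polynomial in $n$.

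**Theorem B.** For every $k\ge5$,
$$0\le\Phi_k(n)-H_k(n)=O(\nu^{k-5}2^\nu).$$
In particular, $H_k(n)=\bigl(1-O(n^{-2/(k-2)})\bigr)\Phi_k(n)$.

**Theorem C.** Let $k\ge4$.

1. We have $(1-o(1))\Phi_k(n)\le D_k(n)\le2^{k-2}\Phi_k(n)$. Hence
$$D_k(n)\asymp n^{\frac{k-3}{k-2}}\,2^{((k-2)!\,n)^{1/(k-2)}}.$$
2. Uniformly in $\xi$, as $\rho\to\infty$,
$$\log_k\gamma_\xi(\rho)=\frac{\bigl(\log\rho-(k-3)\log\log\rho\bigr)^{k-2}}{(k-2)!}+O\bigl((\log\rho)^{k-3}\bigr).$$

The error term in part 2 is absorbed by multiplying $\rho$ by a constant. So part 2 determines the growth type exactly, under the equivalence used in [GŠ].

For $k=4$, Theorems A and C can be derived from [Bou, Gr]; the new cases are $k\ge5$. We do not prove the full Frame–Stewart conjecture, since the argument does not settle the values below $n_0(k)$. The proof of Theorem A is self-contained apart from (1). Theorems B and C also use Bousch's theorem.

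### Method

We give each disk a reward $\lambda$ and charge $1$ for each move. A sequence of moves can be cut so that the small disks all move on both sides of the cut, while on each side the large disks avoid a peg. The difficulty is that the small disks need not ever form a tower on that peg.

If the large disks make a complicated sequence of moves, we show by erasing loops that the small disks gain nothing by this. If the large disks make a simple sequence, many more disks could have been carried along with them, and this loss outweighs any gain.

The idea of studying sequences in which every disk moves is due to Szegedy [Sz]. Lemma 2 is a form of the halving argument of [Sz, CS]. An optimization over a scale parameter, related to our $\lambda$, appears in Bousch's function $\Psi$ [Bou].

## 2. Runs and first estimates

Disks are numbered in increasing order of size. A *configuration* assigns a peg to each disk. A disk may move from peg $i$ to peg $j\ne i$ exactly when no smaller disk lies on $i$ or $j$. This move *touches* $i$ and $j$, and *avoids* the other pegs.

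A *run* $R$ is an initial configuration together with a finite sequence of legal moves in which **every disk moves at least once**. Its length is $|R|$. The empty run, with no disks, is allowed. A *tower* is a configuration with all disks on one peg, and a *tower run* is a run starting from a tower.

We use the following facts freely.

- Keeping only a time interval, and some of the disks that move in it, gives a run. If all moves of a run avoid peg $c$, it is a run on the other pegs.
- While a disk rests on $c$, all moves of larger disks avoid $c$.
- Starting from a tower, the disks make their first moves in increasing order. In particular, if the largest disk moves, then all disks move.

Let $G_k(n)$ and $P_k(n)$ be the least lengths of a run and of a tower run, respectively, with $n$ disks on $k$ pegs. Then $G_k\le P_k\le H_k\le D_k$. Deleting disks shows that all four functions are nondecreasing.

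A run with $n$ disks that passes through a tower at any time has length at least $P_k(n)$. To see this, read it forwards or backwards from that time to a move of the largest disk.

**Lemma 1.**

(a) $H_k(n)=2P_k(n)-1$ for $k\ge3$ and $n\ge1$.

(b) $P_k(s+l)\le2P_k(s)+P_{k-1}(l)-1$ for $k\ge4$, $s\ge1$ and $l\ge0$.

(c) $P_k(s)\ge P_k(s-y)+yP_k(s)/s$ for $0\le y<s$.

*Proof.* (a) In a transfer, the part up to and including the first move of the largest disk is a tower run. So is the reverse of the part beginning with its last move. These parts share at most one move, so $H_k(n)\ge2P_k(n)-1$.

Conversely, a shortest tower run ends with the first move of the largest disk, say from $a$ to $b$. Now perform the earlier moves in reverse, with $a$ and $b$ interchanged. This completes a transfer in $2P_k(n)-1$ moves.

(b) For $l\ge1$, apply (a) to Stewart's inequality $H_k(s+l)\le2H_k(s)+H_{k-1}(l)$. For $l=0$, use $P_k(s)\ge1$.

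(c) From a shortest tower run, delete the $y$ disks that move most often. ∎

**Lemma 2.** Let $k\ge2$ and $j\ge0$ be integers. A run on $k$ pegs of length at most $2^j$ has at most $\binom{j+k-2}{k-2}$ disks.

*Proof.* This is clear if $k=2$ or $j=0$. Otherwise, cut the run into two parts of length at most $2^{j-1}$, and let $A$ and $B$ be the sets of disks moving in them. If $A=B$, use induction.

If $A\ne B$, we may suppose that the smallest disk in the symmetric difference lies in $A$. It rests during the other part, so there the disks of $B\setminus A$ perform a run on $k-1$ pegs. By induction,
$$|A\cup B|\le\binom{j+k-3}{k-2}+\binom{j+k-4}{k-3}\le\binom{j+k-2}{k-2}.\qquad∎$$

**Lemma 3.** $D_k(n)\le2^{k-2}\Phi_k(n)$ for $k\ge3$.

*Proof.* Let $F_k(n)$ be the largest distance from a configuration to the tower on a given peg $a$. It suffices to prove $F_k(n)\le2^{k-3}\Phi_k(n)$. This is classical for $k=3$ and trivial for $n\le1$.

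Otherwise, choose $s$ attaining the minimum that defines $\Phi_k(n)$. Call the $s$ smallest disks small and the rest large, and choose distinct pegs $c,c'\ne a$. Proceed as follows.

1. Gather the small disks on $c$.
2. Gather on $a$ the large disks that are not on $c$.
3. Transfer the small disks to $c'$.
4. Gather all large disks on $a$.
5. Transfer the small disks to $a$.

Steps 2 and 4 use $k-1$ pegs. By induction,
$$F_k(n)\le F_k(s)+2\Phi_k(s)+2F_{k-1}(n-s)\le(2^{k-3}+2)\Phi_k(s)+2^{k-3}\Phi_{k-1}(n-s).$$
The right side is at most $2^{k-3}\Phi_k(n)$. ∎

Put $V_k(x)=x^{k-2}/(k-2)!$. By (2) and Lemmas 2 and 3, for $k\ge3$,
$$\log G_k(n)\sim\log D_k(n)\sim\bigl((k-2)!\,n\bigr)^{1/(k-2)},\tag{3}$$
where $\sim$ means that the ratio tends to 1. We record two consequences, as $x\to\infty$.

**(E1)** If a run on $k$ pegs with $N$ disks has length at most $2^x$, then $N\le(1+o(1))V_k(x)$ and $D_k(N)\le2^{(1+o(1))x}$.

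**(E2)** There is an $N=(1-o(1))V_k(x)$ with $D_k(N)\le2^x$.

For real $\lambda>0$, define the *value* of a run $R$ with $N$ disks by
$$\operatorname{val}_\lambda(R)=\lambda N-|R|.$$
The largest values of a run and of a tower run are
$$U_k(\lambda)=\max_{n\ge0}\bigl(\lambda n-G_k(n)\bigr),\qquad \sigma_k(\lambda)=\max_{n\ge0}\bigl(\lambda n-P_k(n)\bigr).$$

A run of nonnegative value has $G_k(N)\le\lambda N$. By (3), it therefore satisfies
$$N\le(1+o(1))V_k(\log\lambda)\qquad(\lambda\to\infty).\tag{4}$$
Together with (E2), this gives
$$\sigma_k(\lambda)\sim U_k(\lambda)\sim\lambda V_k(\log\lambda).\tag{5}$$

For $\lambda>1$, every maximizer in the definition of $\sigma_k(\lambda)$ is positive. Hence Lemma 1(b) gives, for $k\ge4$,
$$\sigma_k(2\lambda)\ge2\sigma_k(\lambda)+\sigma_{k-1}(2\lambda)+1.\tag{6}$$
Our first goal is equality in (6) for large $\lambda$.

## 3. Splitting a run

From now on, fix $k\ge4$.

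**Lemma 4.** Every nonempty run $Z$ has a move $\tau$ and an integer $s\ge1$ with the following properties. Call disks $1,\dots,s$ *small* and the others *large*.

(a) The move $\tau$ is a move of a small disk. Every small disk moves at or before $\tau$, and also at or after $\tau$.

(b) The moves of large disks before $\tau$ avoid a common peg. The moves of large disks after $\tau$ avoid a common peg, possibly a different one.

(c) If $Z$ is a tower run, no large disk moves before $\tau$.

*Proof.* Let $\alpha(s)$ be the latest of the first-move times of disks $1,\dots,s$. Let $\omega(s)$ be the earliest of their last-move times. Since $\alpha(1)\le\omega(1)$, we can choose $s$ maximal with $\alpha(s)\le\omega(s)$. Both $\tau=\alpha(s)$ and $\tau=\omega(s)$ satisfy (a). If there are no large disks, we are done.

Otherwise, let $f\le f'$ be the first and last move times of disk $s+1$. By maximality, $f>\omega(s)$ or $f'<\alpha(s)$.

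In the first case take $\tau=\omega(s)$. Disk $s+1$ rests before $\tau$, and the small disk moved at $\tau$ rests after $\tau$. This gives (b). The second case is symmetric, with $\tau=\alpha(s)$.

In a tower run we have $\alpha(s)<f$, so the first case applies. All large disks then first move at or after $f>\tau$, which gives (c). ∎

We next describe the constraints that large disks place on small ones.

A *background* consists of a peg $c$, a peg $a$ in the set $Q$ of the other $k-1$ pegs, and a finite word $w$ whose *letters* are two-element subsets of $Q$. We denote a background simply by $w$.

A *run over $w$* is a run with the letters of $w$ inserted, in order, before, among or after its moves, such that at each letter both pegs of that letter are empty. Such a run may use all $k$ pegs.

Let $h_w(y)$ be the least length of a run over $w$ that has $y$ disks, **uses only $Q$**, and starts from the tower on $a$. Thus $h_w(0)=0$. Put
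$$E_w(\mu)=\max_{y\ge0}\bigl(\mu y-h_w(y)\bigr)\ge0.$$

Suppose that $w$ lists the pairs of pegs touched by the moves of a run $X$ on $Q$ with $l$ disks. We can add to $X$ a set of $y$ smaller disks that perform a run on $Q$ over $w$. The result is again a run on $Q$, so
$$\operatorname{val}_\mu(X)+E_w(\mu)\le U_{k-1}(\mu).\tag{7}$$
If $X$ starts from the tower on $a$, the same construction gives
$$|X|+h_w(y)\ge P_{k-1}(l+y),\qquad \operatorname{val}_\mu(X)+E_w(\mu)\le\sigma_{k-1}(\mu).\tag{8}$$

Define the *excess* of a run $R$ over $w$ by
$$\operatorname{exc}_\lambda(R)=\operatorname{val}_\lambda(R)-\sigma_k(\lambda)-E_w(2\lambda).$$
Let $e(\lambda)$ be the supremum of $\max(0,\operatorname{exc}_\lambda(R))$ over all backgrounds and all runs over them. Then $0\le e(\lambda)\le U_k(\lambda)$.

Apply Lemma 4 to a nonempty run $Z$. Let $L$ and $R$ be the runs of the small disks up to $\tau$ and from $\tau$ on. Both include the move $\tau$.

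**Arbitrary runs.** Let $X'$ consist of the large disks that move before $\tau$, with their moves before $\tau$. Let $X''$ consist of the other large disks, with their moves. Each is a run on $k-1$ pegs. Moreover, $L$ is a run over the word of $X'$, and $R$ is a run over the word of $X''$. Counting disks and moves gives
$$\operatorname{val}_{2\lambda}(Z)\le\operatorname{val}_\lambda(L)+\operatorname{val}_{2\lambda}(X')+\operatorname{val}_\lambda(R)+\operatorname{val}_{2\lambda}(X'')+1.$$
By (7), it follows that $U_k(2\lambda)\le2\sigma_k(\lambda)+2U_{k-1}(2\lambda)+2e(\lambda)+1$. Using (6) and replacing $\lambda$ by $\lambda/2$, we obtain, for $\lambda>2$,
$$U_k(\lambda)\le\sigma_k(\lambda)+2U_{k-1}(\lambda)-\sigma_{k-1}(\lambda)+2e(\lambda/2).\tag{9}$$

**Tower runs.** Suppose $Z$ starts from the tower on $a$. Its large disks form a possibly empty tower run $X$. This run takes place after $\tau$ and avoids some peg $c\ne a$. The run $R$ is over the word $w$ of $X$, and
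$$|Z|=|L|+|R|+|X|-1.\tag{10}$$
By (8),
$$\operatorname{val}_{2\lambda}(Z)\le\operatorname{val}_\lambda(L)+\sigma_k(\lambda)+\sigma_{k-1}(2\lambda)+1+\operatorname{exc}_\lambda(R).\tag{11}$$

## 4. The main estimate

Factor a background word greedily into *blocks*, $w=w_1\cdots w_b$. Each block is the longest prefix of what remains whose letters all avoid a common peg of $Q$. This is possible because $|Q|\ge3$. For the empty word, put $b=1$.

A tower can wait out each block on a peg of $Q$ that the block avoids. One further transfer ensures that every disk moves, so
$$h_w(y)\le(b+1)D_{k-1}(y).$$
Write $V=V_{k-1}$. Choosing $y$ by (E2) with $D_{k-1}(y)\le\lambda/(2b)$, we get
$$E_w(2\lambda)\ge(2-o(1))\,\lambda V(x)\qquad\text{as }x=\log(\lambda/b)\to\infty.\tag{12}$$

Let $R$ be a run over $w$. For $1\le i<b$, the *window* $J_i$ is the time interval from the first letter of $w_i$ to the first letter of $w_{i+1}$, inclusive. Distinct windows share no moves of $R$. The letters in any window together cover $Q$. Therefore
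$$\text{a disk that does not move in a window lies on $c$ throughout it.}\tag{13}$$

**Proposition 5.** Put $m=\log\lambda$, $t=(\log m)^2$ and $\varepsilon=1/(10k)$. The following holds for all sufficiently large $\lambda$, depending only on $k$.

Let $R$ be a run over $w$ with $N\ge1$ disks and $\operatorname{val}_\lambda(R)\ge0$. Let $b$ be the number of blocks of $w$.

(i) If $b\le\lambda^\varepsilon$, then $\operatorname{exc}_\lambda(R)\le2e(\lambda/2)-\lambda\log m$.

(ii) If $\lambda^\varepsilon<b\le\lambda2^{-t}$, then $\operatorname{exc}_\lambda(R)\le-\lambda\log m$.

(iii) If $b>\lambda2^{-t}$, then $\operatorname{exc}_\lambda(R)\le0$. More precisely, there is an integer $y$ with $0\le y<N$ such that
$$|R|\ge P_k(N-y)+h_w(y)-y\lambda2^{-t}.\tag{14}$$

*Proof.* Write $T=|R|$. By (4), for large $\lambda$,
$$N\le m^k,\qquad T\le\lambda m^k.\tag{15}$$
All $o(1)$ terms below are uniform in $R$ and $w$.

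**Case (i).** By (9) and (5),
$$\operatorname{val}_\lambda(R)\le\sigma_k(\lambda)+(1+o(1))\lambda V(m)+2e(\lambda/2).$$
Since $(1-\varepsilon)^{k-3}\ge0.9$, estimate (12) gives $E_w(2\lambda)\ge(1.8-o(1))\lambda V(m)$. The claim follows because $V(m)/\log m\to\infty$.

**Case (ii).** Here $x=\log(\lambda/b)$ satisfies $t\le x<(1-\varepsilon)m$. In particular, $\log m=o(x)$. By (15), some window $J$ contains at most $T/(b-1)\le2^{(1+o(1))x}$ moves.

Let $z\ge0$ be maximal such that disks $1,\dots,z$ all move in $J$. Let $Y$ be the set of the other disks moving in $J$, and put $y=|Y|$. If $Y\ne\emptyset$, disk $z+1$ rests on $c$ during $J$, so the moves of $Y$ in $J$ avoid $c$. Applying (E1) with $k$ pegs and with $k-1$ pegs gives
$$D_k(z)\le2^{(1+o(1))x}\le\lambda/2,\qquad y\le(1+o(1))V(x).$$

Delete $Y$ from $R$. By (13), at the start of $J$ all remaining disks larger than $z$ are on $c$. At that moment, insert a detour that gathers disks $1,\dots,z$ on $c$ and then returns them. The new run passes through a tower, so $P_k(N-y)\le T+\lambda$. Thus
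$$\operatorname{val}_\lambda(R)\le\sigma_k(\lambda)+\lambda(y+1).$$
By (12), $\operatorname{exc}_\lambda(R)\le-(1-o(1))\lambda V(x)$. This suffices, because $V(x)\ge t/(k-3)!$.

**Case (iii).** Let $g=\lfloor\sqrt m\rfloor$. Call a window *quiet* if fewer than $g$ disks move in it, and *busy* otherwise.

A busy window contains at least $G_k(g)$ moves. By (3), $\log G_k(g)\asymp m^{1/(2k-4)}$, which grows faster than $t$. Hence, by (15), the number $B$ of busy windows satisfies
$$B+1\le\lambda2^{-10t}.\tag{16}$$

Call a disk *big* if its number exceeds $g$. If big disks exist, then in each quiet window one of the disks $1,\dots,g$ rests, and by (13) it lies on $c$. So no big disk enters or leaves $c$ in a quiet window.

It follows that, during a quiet window $J_i$, the set $Y_i$ of big disks off $c$ is constant. By (13), each disk of $Y_i$ moves in $J_i$. If $J_i$ and $J_{i+1}$ are both quiet, then $Y_i=Y_{i+1}$, since these windows share an endpoint.

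Some window contains at most $T/(b-1)\le2^{2t}$ moves, and it is quiet because $G_k(g)>2^{2t}$. Define
$$y=\min\{|Y_i|:J_i\text{ is quiet}\}.$$
Then $y<N$, since disk 1 is not big. Applying (E1) to the big disks moving in the window just mentioned gives
$$D_{k-1}(y)\le2^{3t}.\tag{17}$$

Let $W$ be the total number of moves in quiet windows. We prove two inequalities involving $W$.

*First inequality:*
$$h_w(y)\le W+\lambda2^{-6t}.\tag{18}$$

For each maximal string $J_i,\dots,J_j$ of consecutive quiet windows, choose $y$ disks from the common set $Y_i=\dots=Y_j$. Their moves in these windows form a run on $Q$ over $w_i\cdots w_j$. There are at most $B+1$ such strings, and these runs have total length at most $W$.

Exactly $B+1$ blocks are not covered in this way: those belonging to busy windows, and $w_b$. For each of them, take a tower of $y$ disks resting on a peg of $Q$ that the block avoids.

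Identify the disks in these pieces by their order of size. Starting from the tower on $a$, concatenate the pieces in order. Before each piece, insert a shortest path on $Q$ to its initial configuration. This gives a run on $Q$ over $w$ of length at most $W+2(B+1)D_{k-1}(y)$. Now (16) and (17) give (18).

*Second inequality:*
$$P_k(N-y)\le T-W+\sqrt\lambda.\tag{19}$$

Choose a quiet window $J_i$ with $|Y_i|=y$, and delete $Y_i$ from all of $R$. Let $u$ be the configuration of the remaining disks at the start of $J_i$. In $u$, all big disks are on $c$. So $u$ can be reached from the tower on $c$ in at most $D_k(g)\le k^g$ moves.

From $u$, follow the remaining run forwards or backwards to a moment when its largest disk is off $c$. Such a moment exists because that disk moves.

Erase loops from the combined walk. We obtain a path without repeated configurations, whose steps form a subsequence of the steps of the walk. It starts at the tower on $c$ and ends with the largest disk off $c$. Hence it has at least $P_k(N-y)$ steps.

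We count these steps according to their origin.

- At most $k^g$ come from the initial path to $u$.
- At most $T-W$ come from moves outside quiet windows.
- Every other step starts at a configuration with fewer than $g$ disks off $c$, by (13). There are at most $(kN)^g$ such configurations, and the path visits each at most once.

By (15), $k^g+(kN)^g=2^{O(\sqrt m\log m)}\le\sqrt\lambda$. This proves (19).

*Proof of (14).* If $y\ge1$, combine (18) and (19), using $\lambda2^{-6t}+\sqrt\lambda\le\lambda2^{-t}$.

If $y=0$, we must prove $T\ge P_k(N)$ with no error term. If some window contains no move, then $R$ passes through a tower by (13), and we are done. Otherwise every quiet window contains a move, so
$$W\ge b-1-B\ge\lambda2^{-t}-\lambda2^{-10t}\ge\sqrt\lambda.$$
Then (19) gives $T\ge P_k(N)$.

Finally, (14) implies
$$\lambda N-T\le\bigl(\lambda(N-y)-P_k(N-y)\bigr)+\bigl(2\lambda y-h_w(y)\bigr)\le\sigma_k(\lambda)+E_w(2\lambda).$$
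Thus $\operatorname{exc}_\lambda(R)\le0$. ∎

**Corollary 6.** There is $\lambda_0=\lambda_0(k)>1$ such that, for all real $\lambda\ge\lambda_0$, we have $e(\lambda)=0$ and
$$\sigma_k(2\lambda)=2\sigma_k(\lambda)+\sigma_{k-1}(2\lambda)+1.\tag{20}$$

*Proof.* Empty runs and runs of negative value have nonpositive excess. So Proposition 5 gives a $\lambda_1$ such that
$$\frac{e(\lambda)}{\lambda}\le\max\Bigl(0,\ \frac{e(\lambda/2)}{\lambda/2}-1\Bigr)\qquad(\lambda\ge\lambda_1).$$
On $[\lambda_1/2,\lambda_1]$, the ratio $e(\lambda)/\lambda$ is at most $2U_k(\lambda_1)/\lambda_1$. It therefore vanishes after a bounded number of doublings, and remains zero.

Once $e(\lambda)=0$, inequality (11) and the bound $\operatorname{val}_\lambda(L)\le\sigma_k(\lambda)$ give the reverse of (6). ∎

## 5. Proof of Theorem A

Identity (20) concerns only the lower convex envelope of $P_k$. To pass to $P_k$ itself, we first show that $P_k$ meets this envelope at bounded intervals.

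Let $M_k(\mu)$ be the set of integers $n\ge0$ maximizing $\mu n-P_k(n)$. The function $\sigma_k$ is convex, and locally it is a maximum of finitely many affine functions. Its left and right derivatives at $\mu$ are $\min M_k(\mu)$ and $\max M_k(\mu)$.

**Lemma 7.** For each $k\ge3$ there is an integer $K_k$ such that, for all $\mu>0$, consecutive elements of $M_k(\mu)$ differ by at most $K_k$.

*Proof.* The sequence $P_3=(0,1,2,4,8,\dots)$ is convex, so we may take $K_3=1$.

Let $k\ge4$ and $\lambda>\lambda_0$. By Lemma 1(b) and (20),
$$M_k(\lambda)+M_{k-1}(2\lambda)\subseteq M_k(2\lambda).$$
Taking one-sided derivatives in (20) shows that the two sides have the same minimum and the same maximum.

For finite nonempty sets $S,S'$ of integers, the sumset contains $(S+\min S')\cup(\max S+S')$. Hence the largest gap in $M_k(2\lambda)$ is at most the largest gap occurring in $M_k(\lambda)$ or $M_{k-1}(2\lambda)$. By induction on $k$ and on the number of doublings, we may take
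$$K_k=\max\bigl(K_{k-1},\ \max M_k(2\lambda_0)\bigr).\qquad∎$$

Put $K=K_k$ and let $n$ be large. The slope of $\sigma_k$ increases from $0$ to $\infty$, so there is a $\lambda$ with
$$\min M_k(2\lambda)\le n\le\max M_k(2\lambda).$$
Moreover, $\lambda\to\infty$ as $n\to\infty$. By Lemma 7, some $n'\in M_k(2\lambda)$ satisfies $n\le n'\le n+K$.

Let $Z$ be a shortest tower run with $n$ disks. Since $P_k(n)\le P_k(n')$,
$$\operatorname{val}_{2\lambda}(Z)\ge\sigma_k(2\lambda)-2K\lambda.$$
Split $Z$ into $L,R,X$ as in (10), with $s$ small disks and background $w$. From (11) and (20),
$$\bigl(\sigma_k(\lambda)-\operatorname{val}_\lambda(L)\bigr)+\bigl(-\operatorname{exc}_\lambda(R)\bigr)\le2K\lambda.$$
Both summands are nonnegative, so each is at most $2K\lambda$. Let $m$ and $t$ be as in Proposition 5.

**The run $R$.** By (5), for large $n$ we have $\operatorname{val}_\lambda(R)\ge\sigma_k(\lambda)-2K\lambda\ge0$. So Proposition 5 applies. Cases (i) and (ii) are impossible, because $e(\lambda/2)=0$ and $\log m>2K$. Therefore, for some $0\le y<s$,
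$$|R|\ge P_k(s-y)+h_w(y)-y\lambda2^{-t}.\tag{21}$$

**The run $L$.** We have
$$\lambda s-P_k(s)\ge\operatorname{val}_\lambda(L)\ge\sigma_k(\lambda)-2K\lambda\ge\lambda(s+1)-P_k(s+2K+1).$$
Thus $P_k(s+2K+1)\ge\lambda$. Lemma 1(b) gives $P_k(j+1)\le2P_k(j)$ for $j\ge1$, so $P_k(s)\ge\lambda2^{-2K-1}$.

By (15), $s\le m^k$. Hence $P_k(s)/s\ge\lambda2^{-t}$ for large $n$. Lemma 1(c) now gives
$$|L|\ge P_k(s)\ge P_k(s-y)+y\lambda2^{-t}.\tag{22}$$

**Conclusion.** The terms $y\lambda2^{-t}$ in (21) and (22) cancel. Put $s'=s-y\ge1$. By (10) and (8),
$$P_k(n)\ge2P_k(s')+h_w(y)+|X|-1\ge2P_k(s')+P_{k-1}(n-s')-1.$$
Here $s'<n$, since otherwise $P_k(n)\le1$. By Lemma 1(a),
$$H_k(n)\ge2H_k(s')+H_{k-1}(n-s').$$
Stewart's construction gives the opposite inequality for every $s'$. This proves the recurrence.

Every $o(1)$ term used above comes from the explicit formula (1) and the explicit bounds of Lemmas 2 and 3. Thus $\lambda_1$, $\lambda_0$, $K_k$ and $n_0(k)$ can all be bounded effectively. ∎

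## 6. Proof of Theorem B

Put $P_k^*(0)=0$ and $P_k^*(n)=(\Phi_k(n)+1)/2$ for $n\ge1$. By (1), this sequence is convex. Define
$$\sigma_k^*(\lambda)=\max_{n\ge0}\bigl(\lambda n-P_k^*(n)\bigr),\qquad \Delta_k(\lambda)=\frac{\sigma_k(\lambda)-\sigma_k^*(\lambda)}{\lambda}\ge0.$$

The sequences $P_k^*$ satisfy the inequality of Lemma 1(b), so the functions $\sigma_k^*$ satisfy (6). Subtracting that inequality from (20) gives
$$\Delta_k(2\lambda)\le\Delta_k(\lambda)+\Delta_{k-1}(2\lambda)\qquad(\lambda\ge\lambda_0(k)).$$
Bousch's theorem $H_4=\Phi_4$ gives $\Delta_4=0$. Each $\Delta_k$ is bounded on $[\lambda_0,2\lambda_0]$. Summing over doublings and inducting on $k$, we obtain
$$\Delta_k(\lambda)=O\bigl((\log\lambda)^{k-5}\bigr)\qquad(k\ge5).\tag{23}$$

Given $n$, take $\lambda=P_k^*(n)-P_k^*(n-1)$. By (1), $\lambda\asymp2^\nu$. By convexity, $\sigma_k^*(\lambda)=\lambda n-P_k^*(n)$. Therefore
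$$P_k(n)\ge\lambda n-\sigma_k(\lambda)=P_k^*(n)-\lambda\Delta_k(\lambda)=P_k^*(n)-O(\nu^{k-5}2^\nu).$$
Lemma 1(a) gives the first assertion of Theorem B, and (2) gives the second. ∎

## 7. Proof of Theorem C

Part 1 follows from $H_k\le D_k$, Lemma 3 and (2), together with Theorem B for $k\ge5$ and Bousch's theorem for $k=4$.

For part 2, regard $\xi$ as a configuration of infinitely many disks. The generator $a_{(ij)}$ of $H^{(k)}$ makes the unique legal move between pegs $i$ and $j$, or does nothing if both are empty. Put
$$r=k-2,\qquad u=\log\rho-(r-1)\log\log\rho,\qquad\lambda=2^u.$$
We must show that $\log_k\gamma_\xi(\rho)=u^r/r!+O(u^{r-1})$.

**Lower bound.** Let $n=\lfloor(u-C)^r/r!\rfloor$. By Lemma 3 and (2), $D_k(n)=O(u^{r-1}2^{u-C})$. This is at most $\rho$ if $C$ is a sufficiently large constant.

The $n$ smallest disks can be moved regardless of the positions of the others. So all their configurations occur in the ball of radius $\rho$, and $\gamma_\xi(\rho)\ge k^n$.

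**Upper bound.** By (9), Corollary 6, (5) and (23), or $\Delta_4=0$ when $k=4$,
$$U_k(\lambda)\le\sigma_k^*(\lambda)+O(\lambda u^{r-1}).$$
The ratio $\sigma_k^*(\lambda)/\lambda$ is at most the number of increments of $P_k^*$ that are smaller than $\lambda$. By (1), this number is at most $\binom{\lceil u\rceil+1+r}{r}$.

Suppose that $N$ distinct disks move along a path of length at most $\rho$ starting at $\xi$. Then $\lambda N-\rho\le U_k(\lambda)$. Since $\rho/\lambda=(\log\rho)^{r-1}$, we get $N\le N_0$ for an integer
$$N_0=u^r/r!+O(u^{r-1})$$
that does not depend on $\xi$.

The disks that move form an initial segment of each of the $k$ stacks of $\xi$. So there are at most $(N_0+1)^k$ possibilities for this set of disks, and at most $k^{N_0}$ possibilities for their final positions. Hence
$$\gamma_\xi(\rho)\le(N_0+1)^k\,k^{N_0}.$$
Since $r\ge2$, the logarithm of the first factor is $O(u^{r-1})$. This completes the proof. ∎

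## References

[BH+] T. Bousch, A. M. Hinz, S. Klavžar, D. Parisse, C. Petr and P. K. Stockmeyer, A note on the Frame–Stewart conjecture, *Discrete Math. Algorithms Appl.* 11 (2019).

[Bon] I. Bondarenko, Growth of Schreier graphs of automaton groups, *Math. Ann.* 354 (2012), 765–785.

[Bou] T. Bousch, La quatrième tour de Hanoï, *Bull. Belg. Math. Soc. Simon Stevin* 21 (2014), 895–912.

[CS] X. Chen and J. Shen, On the Frame–Stewart conjecture about the Towers of Hanoi, *SIAM J. Comput.* 33 (2004), 584–589.

[F] J. S. Frame, Solution to advanced problem 3918, *Amer. Math. Monthly* 48 (1941), 216–217.

[GŠ] R. Grigorchuk and Z. Šunić, Asymptotic aspects of Schreier graphs and Hanoi Towers groups, *C. R. Math. Acad. Sci. Paris* 342 (2006), 545–550.

[Gr] C. Grosu, A new lower bound for the Towers of Hanoi problem, *Electron. J. Combin.* 23(1) (2016), #P1.22.

[KMP] S. Klavžar, U. Milutinović and C. Petr, On the Frame–Stewart algorithm for the multi-peg Tower of Hanoi problem, *Discrete Appl. Math.* 120 (2002), 141–157.

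[St] B. M. Stewart, Solution to advanced problem 3918, *Amer. Math. Monthly* 48 (1941), 217–219.

[Sz] M. Szegedy, In how many steps the $k$ peg version of the Towers of Hanoi game can be solved?, in *STACS 99*, Lecture Notes in Comput. Sci. 1563, Springer, 1999, 356–361.
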